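# Periodic and quasi-periodic smooth solutions for the incompressible 2D Euler equations in convex domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct $C^\infty$ solutions of the unforced 2D Euler equations in convex planar domains which are quasi-periodic in time, with any prescribed number of frequencies, and whose vorticity has a single, nondegenerate critical point. We also construct real-analytic, non-stationary solutions in which all particles return to their initial positions simultaneously.

**Contents.** 1. Introduction. 2. The equations. 3. Closed geodesics and proof of Theorem 2.4. 4. The KAM scheme and proof of Theorem 2.3. A. The linear frequencies. B. Two linear estimates.

## 1 Introduction

Let $\Omega\subset\mathbb R^2$ be a smooth, bounded, simply connected domain. We study the incompressible Euler equations

$$\partial_t\omega+v\cdot\nabla\omega=0,\qquad v=\nabla^\perp\psi=(-\partial_2\psi,\partial_1\psi),\qquad \Delta\psi=\omega,\qquad\psi|_{\partial\Omega}=0.\tag{1.1}$$

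Our goal is to find smooth vortices that change shape for all time without ever mixing.

Castro, Córdoba and Gómez-Serrano [8] obtained non-stationary, non-mixing $C^2$ vorticities in the plane by smoothing the edge of a circular patch. Their solutions rotate rigidly. So do the non-uniform vortices of García, Hmidi and Soler [17] and the $C^\infty$ vortices of Radu and Stevenson [21]. All of these are steady in a moving frame.

Non-rigid recurrent motions have been constructed for vortex patches by KAM and Nash–Moser methods. We refer to Berti, Hassainia and Masmoudi [6], Hassainia and Roulley [19], Hassainia, Hmidi and Masmoudi [18], and Franzoi, Hmidi and Montalto [16], which also surveys the subject.

For smooth vorticity, Baldi and Montalto [4] proved a KAM theorem in the presence of a quasi-periodic force. Without forcing, Crouseilles and Faou [11] and Enciso, Peralta-Salas and Torres de Lizaur [15] obtained quasi-periodic solutions by gluing. Their solutions consist of radial vortices which move rigidly, do not interact, and are surrounded by regions of constant vorticity. Explicit non-stationary solutions on manifolds with symmetries can be found in [20].

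We prove two results in convex domains without continuous symmetry.

1. Theorem 2.3 gives smooth invariant tori of (1.1) of any dimension. To our knowledge it is the first KAM theorem for time quasi-periodic solutions of the unforced equations with smooth vorticity in a bounded planar domain.
2. Theorem 2.4 gives real-analytic, non-stationary solutions with periodic flow map. In Arnold's description [3] these are closed geodesics of the group of area-preserving diffeomorphisms.

The closed geodesics known in planar domains are stationary and are called isochronal flows [14]. Drivas and Elgindi [13] explain how to obtain isochronal flows by deforming elliptical ones (see also [9]), and explicit examples occur among the Ptolemaic flows of Abrashkin and Yakubovich [1]. We bifurcate from flows of this kind.

There are three difficulties.

* A smooth vortex has a continuum of level curves. If their rotation numbers vary, a dense set of them resonates with the oscillation. We therefore treat the vorticity profile as an unknown, and choose it so that *all level curves have the same rotation number*.
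* The linear frequencies then accumulate at every nonzero integer. We do not diagonalize the linearized operator. We only reduce it to constant coefficients, and we exclude resonances using a Schatten class bound.
* This reduction gives no regularity across the level curves. We recover it from ellipticity, in spaces defined by polynomial approximation.

Our use of the tangent vectors of an approximate torus follows the idea of [12, 5].

Section 2 rewrites (1.1) as an equation for the level curves and states the results. Section 3 treats stationary and periodic solutions, and Section 4 quasi-periodic ones. The appendices contain three auxiliary lemmas. In Section 3 we use the following theorem.

**Theorem 1.1 (Crandall–Rabinowitz [10]).** *Let $Y$ be a Banach space and $\mathcal F$ a $C^2$ map from a neighborhood of $(0,\lambda_0)\in Y\times\mathbb R$ to $Y$, with $\mathcal F(0,\lambda)=0$. Put $T(\lambda)=\partial_u\mathcal F(0,\lambda)$. Suppose that $\ker T(\lambda_0)=\mathbb Ru_0\neq0$, that the range of $T(\lambda_0)$ has codimension one, and that it does not contain $T'(\lambda_0)u_0$. Then $\mathcal F$ vanishes on a continuous curve $(u(s),\lambda(s))$ with $\lambda(0)=\lambda_0$ and $u(s)=su_0+o(s)$.*

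## 2 The equations

We identify $\mathbb R^2$ with $\mathbb C$ and write $x=re^{i\theta}$ for points of the unit disc $D$. For small $p=(p_2,\dots,p_K)\in\mathbb R^{K-1}$ put

$$\Theta_p(x)=\Big(1-\sum_{n=2}^K np_n^2\Big)^{-1/2}\Big(x+\sum_{n=2}^Kp_n\bar x^n\Big),\qquad\Omega_p=\Theta_p(D).$$

The domain $\Omega_p$ is strictly convex, has analytic boundary, and has area $\pi$.

The torus $\mathbb T^{d+1}$ acts on functions $f(\varphi,x)$ on $\mathbb T^d\times D$ by translating $\varphi$ and rotating $x$. For $k=(l,j)\in\mathbb Z^d\times\mathbb Z$, let $f_k$ be the component of $f$ with angular dependence $e^{i(l\cdot\varphi+j\theta)}$. The *mean* $\langle f\rangle=f_0$ depends only on $r$. We call $f$ even or odd according to its parity under $(\varphi,x)\mapsto(-\varphi,\bar x)$. For $\nu\in\mathbb R^d$ we set

$$\mathcal D=\nu\cdot\partial_\varphi+\partial_\theta,\qquad\nu(k)=l\cdot\nu+j,\qquad\{f,g\}=\nabla^\perp f\cdot\nabla g .$$

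These operations act componentwise on maps, and $|k|$ is the $\ell^1$ norm.

A map $X=\Theta_p\circ W$ is *admissible* if $W(\varphi,\cdot)$ is $C^1$-close to the identity, $W_1$ is even, $W_2$ is odd, and

$$\{X_1,X_2\}=1\ \text{ in }D,\qquad|W|=1\ \text{ on }\partial D.\tag{2.1}$$

Each $X(\varphi,\cdot)$ is then an area-preserving diffeomorphism from $\overline D$ to $\overline\Omega_p$. Define

$$\zeta=\zeta(X,\nu)=\{\mathcal DX_1,X_1\}+\{\mathcal DX_2,X_2\}.$$

This function is even.

**Lemma 2.1.** *Let $X$ be smooth and admissible, and put $V=(\mathcal DX)\circ X^{-1}$. If*

$$\mathcal D\zeta=0,\tag{2.2}$$

*then $v(t,\cdot)=V(\nu t,\cdot)$ solves (1.1) in $\Omega_p$. Its vorticity is $\zeta\circ X^{-1}$, and its particle paths are $t\mapsto X(\nu t,e^{it}x)$.*

*Proof.* The maps $x\mapsto X(\nu t,e^{it}x)$ preserve area, have image $\overline\Omega_p$, and have velocity $v$. So $v$ is divergence free and tangent to the boundary. Since $X$ preserves brackets, $\zeta=(\operatorname{curl}V)\circ X$. Equation (2.2) says that this quantity is constant along paths. ∎

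### 2.1 Linearizing equation (2.2)

Write

$$F=\langle\zeta\rangle,\qquad E=\zeta-F,\qquad\beta=F'(r)/r,\qquad\Delta_Xf=\sum_{i=1}^2\{\{f,X_i\},X_i\}.$$

The operator $\Delta_X$ is symmetric and in divergence form. For admissible $X$ it is the pull-back of the Laplacian.

For admissible $X$ the field $(DX)^{-1}\partial_{\varphi_i}X$ is divergence free and tangent to $\partial D$. Hence $\partial_{\varphi_i}X=\{\kappa_i,X\}$, with $\kappa_i$ even and zero on $\partial D$. If $G_0$ is the Dirichlet inverse of $-\Delta$, then

$$\kappa_i=-G_0\operatorname{div}(\partial_{\varphi_i}X_2\nabla X_1-\partial_{\varphi_i}X_1\nabla X_2).\tag{2.3}$$

**Lemma 2.2.** *Let $X$ be admissible and put $\mathcal L=\Delta_X\mathcal D-\beta\partial_\theta$. The derivative of $\zeta$ in the direction $(\dot X,\dot\nu)=(\{h,X\},\alpha)$ is*

$$\mathcal Lh+\alpha\cdot\Delta_X\kappa+\{h,E\}.\tag{2.4}$$

*In particular,*

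$$\mathcal L\kappa_i=\partial_{\varphi_i}E-\{\kappa_i,E\}.\tag{2.5}$$

*Proof.* The operator $\mathcal D$ is a derivation of the bracket. By the Jacobi identity, the derivative in $X$ is therefore $\Delta_X\mathcal Dh+\{h,\zeta\}$. Moreover $\{h,F\}=-\beta\partial_\theta h$. The derivative in $\nu$ is $\sum_i\{\alpha\cdot\partial_\varphi X_i,X_i\}=\alpha\cdot\Delta_X\kappa$. For (2.5), take $h=\kappa_i$ and $\alpha=0$. ∎

Here are our results.

**Theorem 2.3.** *Let $d\ge1$. There are $K\ge2$ and an open set $\mathcal P\subset\mathbb R^{K-1}$, with $0$ in its closure, such that the following holds. For almost every $p\in\mathcal P$, equation (1.1) in $\Omega_p$ has a sequence of solutions $v(t,\cdot)=V(\nu t,\cdot)$ with these properties.*

1. *$V\in C^\infty(\mathbb T^d\times\overline\Omega_p)$, the map $\varphi\mapsto V(\varphi,\cdot)$ is an embedding of $\mathbb T^d$, and $(\nu,1)$ is Diophantine.*
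2. *$\operatorname{curl}V=F\circ X^{-1}$, where $X$ is smooth and admissible, and $F$ is smooth and radial with $F'(r)/r>0$ on $\overline D$. Thus the vorticity has exactly one critical point at each time, and it is nondegenerate. The particle paths are $t\mapsto X(\nu t,e^{it}x)$.*
3. *Along the sequence, $V$ converges in $C^\infty$ to a real-analytic stationary solution.*

Let $z_{j,n}$ be the $n$-th positive zero of the Bessel function $J_j$.

**Theorem 2.4.** *Take $K=2$ and $p_2=\varepsilon$. For every sufficiently large integer $q$ there is a curve $(\varepsilon(s),v_s)$, defined for small $|s|$, with*

$$\varepsilon(0)^2=\frac{z_{2,1}^2}{96\,q}\big(1+O(q^{-1/2})\big),$$

*such that $v_s$ solves (1.1) in $\Omega_{\varepsilon(s)}$, is real analytic on $\mathbb R\times\overline\Omega_{\varepsilon(s)}$, and is non-stationary for $s\ne0$. Both $v_s$ and all its particle paths have period $2\pi q$.*

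**Corollary 2.5.** *For every $d$ there is an Euler flow in a convex planar domain whose orbit is dense in a $d$-dimensional torus, and whose vorticity and flow map stay bounded in every $C^m$. There are convex planar domains whose group of area-preserving diffeomorphisms has a closed geodesic with non-stationary velocity.*

*Proof.* The flow map sends $X(0,x)$ to $X(\nu t,e^{it}x)$. It therefore ranges in a compact family of smooth maps, and it is periodic in the case of Theorem 2.4. ∎

**Remark 2.6.** The boundary is essential for solutions of this type. Alazard and Said [2] showed that the differential of the flow map is unbounded for every nonzero smooth vorticity on $\mathbb T^2$. We make no claim in the whole plane, and we do not claim analyticity in Theorem 2.3.

## 3 Closed geodesics and proof of Theorem 2.4

### 3.1 Step 1. The functional setting

A *weight* is an even, submultiplicative function $w:\mathbb Z^{d+1}\to[1,\infty)$ with $w(0)=1$ and $w(0,\pm1)\le6$. We give $H^s(D)$ a rotation-invariant Hilbert norm. For $s\in\mathbb N\cup\{0\}$ and $0\le\rho\le4$, define $\mathcal A^s=\mathcal A^s_{w,\rho}$ by the norm

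$$\inf\ \sum_m w(l_m,j_m)\,e^{\rho n_m}\|f^m\|_{H^s}.$$

The infimum is over all expansions $f=\sum_me^{il_m\cdot\varphi}f^m(x)$ in which $f^m$ is a polynomial of degree at most $n_m$ and $\partial_\theta f^m=ij_mf^m$. This is a Banach space, being a quotient of an $\ell^1$ sum. The norm of $f$ is the sum of the norms of the $f_k$.

**Lemma 3.1.** *The following hold, with constants independent of $w$ and $\rho$.*

(a) *Multiplication maps $\mathcal A^{\max(s,2)}\times\mathcal A^s$ to $\mathcal A^s$. The operators $\nabla:\mathcal A^{s+1}\to\mathcal A^s$, $G_0:\mathcal A^s\to\mathcal A^{s+2}$ and $r^{-1}\partial_r\langle\cdot\rangle:\mathcal A^{s+2}\to\mathcal A^s$ are bounded.*

(b) *For $\rho=0$ the norm equals $\sum_kw(k)\|f_k\|_{H^s}$.*

(c) *For $\rho'<\rho$, the inclusion $\mathcal A^0_{w,\rho}\subset\mathcal A^s_{w,\rho'}$ has norm at most $C_s(\rho-\rho')^{-2s}$. If $\rho>0$, the elements of $\mathcal A^0_{w,\rho}$ are analytic in $x\in\overline D$.*

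*Proof.* The operations in (a) are bounded between the corresponding Sobolev spaces. For the last one, use $F'(r)/r=\int_0^1(\Delta F)(tx)\,t\,dt$. Products add degrees and Fourier indices. The three operators preserve polynomials, raise the degree by at most $2$, and shift $j$ by at most $1$. This proves (a).

Part (b) follows from the density of polynomials. Part (c) follows from Markov's inequality $\|\nabla f\|_{L^2}\le Cn^2\|f\|_{L^2}$ and the Bernstein–Walsh inequality, for polynomials of degree $n$. ∎

We call a map *uniformly analytic* if it has a bounded holomorphic extension to a complex ball, with radius and bound independent of $w$ and $\rho$.

**Lemma 3.2.** *There is a uniformly analytic map $(W,p)\mapsto\mathcal R_p(W)\in\mathcal A^5$, defined near $(x,0)$ for $W\in\mathcal A^5$ with $W_1$ even and $W_2$ odd, such that $\Theta_p\circ\mathcal R_p(W)$ is admissible. If $X=\Theta_p\circ W$ is already admissible, and $h$ is odd and vanishes on $\partial D$, then*

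$$\mathcal R_p(W+\{h,W\})=W+\{h,W\}+O\big(\|\{h,W\}\|_{\mathcal A^5}^2\big).\tag{3.1}$$

*Proof.* Let $u=\mathcal N(f,g)$ solve

$$\Delta u=f-c\ \text{ in }D,\qquad2\partial_ru=g\ \text{ on }\partial D,\qquad\int_Du=0,$$

where $c=c(\varphi)$ is fixed by compatibility. As in Lemma 3.1(a), $\mathcal N:\mathcal A^4\times\mathcal A^5\to\mathcal A^6$ is bounded. For even $u$ with $\int_Du=0$, consider the equation

$$\mathcal N\big(\det D[\Theta_p(W+\nabla u)]-1,\ |W+\nabla u|^2-1\big)=0 .$$

It is polynomial in $(W,u)$, and its $u$-derivative at $(W,p,u)=(x,0,0)$ is the identity. We solve it by the implicit function theorem and put $\mathcal R_p(W)=W+\nabla u$.

The boundary condition in (2.1) holds, and the Jacobian is independent of $x$. The Jacobian equals $1$ because $|\Omega_p|=\pi$.

If $X$ is admissible, then $u=0$. The derivatives of the two constraints in the direction $\{h,W\}$ are $\{h,\{X_1,X_2\}\}$ and $\{h,|W|^2\}|_{\partial D}$. Both vanish, which gives (3.1). ∎

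We write $X\oplus h=\Theta_p\circ\mathcal R_p(W+\{h,W\})$.

### 3.2 Step 2. The stationary branch

**Lemma 3.3.** *For small $p$ there is an admissible $X_p=\Theta_p\circ W_p$, independent of $\varphi$, with $E=0$. It is analytic in $p$ with values in $\mathcal A^s_{w,\rho}$ for each $s$, uniformly in $w$ and $\rho\le1$. Moreover $W_p=x+O(|p|^2)$ and*

$$\beta_p=\sum_{n=2}^K4n^2(n^2-1)p_n^2\,r^{2n-4}+O(|p|^3).\tag{3.2}$$

*Proof.* We work with functions independent of $\varphi$, and with $\rho=4$. Let $u\in\mathcal A^6_{1,4}$ be even, of mean zero, and zero on $\partial D$. Put

$$X=\Theta_p\circ\mathcal R_p(x+\nabla^\perp\partial_\theta^{-1}u)\in\mathcal A^5_{1+|j|,4}.$$

Then $-G_0E$ lies in the same space as $u$. By (2.4), its $u$-derivative at $(u,p)=(0,0)$ is the identity. The implicit function theorem gives $X_p$. The bounds in the other spaces follow from Lemma 3.1(c), because $w(0,j)\le e^{2n}$ when $|j|\le n$.

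At $X=x$, the derivatives of the Jacobian and of $\zeta$ in a direction $Y$ are $\operatorname{div}Y$ and $\operatorname{curl}\partial_\theta Y+\operatorname{div}Y$. Both vanish for $Y=\bar x^n$. Hence $W_p=x+O(|p|^2)$.

Now write $X_p=\sum_jc_j(r)e^{ij\theta}$. Stokes' theorem gives $r^2=\sum j|c_j|^2$ and $\int_0^rF(r')r'dr'=\sum j^2|c_j|^2$. Therefore

$$\int_0^rF(r')r'dr'=r^2+\sum_jj(j-1)|c_j|^2=r^2+\sum_nn(n+1)p_n^2r^{2n}+O(|p|^3).$$

This identifies the Taylor polynomial of degree two of the analytic map $p\mapsto\beta_p$, and (3.2) follows. ∎

### 3.3 Step 3. The linear part and transversality

Let $d=1$, $\nu=1/q$ and $p_2=\varepsilon=(\lambda/q)^{1/2}$. The bifurcation parameter is $\lambda$. For $k=(l,j)$ put $m=l+qj$, so that $\nu(k)=m/q$. We use the weights $w_0=e^{|m|/q}$ and $w_1=(1+|m|/q)w_0$.

Let $\Pi_*$ remove the components with $m=0$. Let $Y$ be the space of real, even $u\in\mathcal A^6_{w_0,1}$ with $u=\Pi_*u$ and $u|_{\partial D}=0$. For $u\in Y$ we have $\mathcal D^{-1}u\in\mathcal A^6_{w_1,1}$. So

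$$\mathcal F(u,\lambda)=-G_0\Pi_*\,\zeta(X_p\oplus\mathcal D^{-1}u,\nu)$$

is analytic near $u=0$, with values in $Y$. It vanishes at $u=0$, and its zeros solve (2.2).

We have $\Delta_{X_p}=\Delta+O(\varepsilon)$, $\beta_p=48\varepsilon^2+O(\varepsilon^3)$ and $\|\mathcal D^{-1}\|\le q$. Hence (2.4) gives

$$\partial_u\mathcal F(0,\lambda)=I-\lambda\mathcal K_0+O(q^{-1/2}),\qquad(\mathcal K_0u)_k=-48\frac jmG_0u_k.\tag{3.3}$$

The error is bounded in operator norm, together with its $\lambda$-derivative, for $\lambda$ in compact subsets of $(0,\infty)$.

The operator $\mathcal K_0$ is an $\ell^1$ direct sum of blocks indexed by $(m,j)$. These blocks do not depend on $q$, apart from a scalar factor in their norms. Blocks with $j=0$ vanish. The others have norm at most $C/|mj|$, because $\partial_\theta^2G_0$ is bounded.

Each block is compact. Indeed, by Rellich's theorem, the $H^6$-orthogonal projections onto polynomials of degree at most $M$ converge in norm to the inclusion $\mathcal A^8\subset\mathcal A^6$. Thus $\mathcal K_0$ is compact, and its resolvent bounds are independent of $q$.

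The nonzero eigenvalues of $\mathcal K_0$ are $-48j/(mz_{j,n}^2)$ with $j\ge1$. The eigenfunctions are $J_j(z_{j,n}r)\cos(l\varphi+j\theta)$. They belong to $Y$ because they are entire in $x$.

The quotient $z_{j,1}^2/j$ has a unique minimum, $13.18\ldots$, at $j=2$. For $j\le13$ this is read from tables of Bessel zeros, the next value being $13.56\ldots$ at $j=3$. For $j\ge14$ it follows from $z_{j,1}>j$.

So the largest eigenvalue is $\mu_*=96/z_{2,1}^2$, attained only at $(m,j,n)=(-1,2,1)$. It is algebraically simple, since $\mathcal K_0$ is symmetric in $L^2$.

By (3.3), for large $q$ and $\lambda$ near $1/\mu_*$, the operator $\partial_u\mathcal F(0,\lambda)$ has an isolated, algebraically simple eigenvalue equal to $1-\lambda\mu_*+O(q^{-1/2})$ in $C^1$. This eigenvalue crosses zero with nonzero speed at some $\lambda_q=1/\mu_*+O(q^{-1/2})$. These facts give all the hypotheses of Theorem 1.1. The kernel vector $u_q$ has a nonzero component with $l=-1-2q$.

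We obtain solutions $u(s)=su_q+o(s)$. By Lemma 2.2, their Eulerian vorticity differs from the stationary one by $s(\Delta_{X_p}u_q)\circ X_p^{-1}+o(s)$. Hence it depends on $\varphi$ for small $s\neq0$.

Finally, $|l|\le|m|+qn$ for polynomials of degree $n$, so $X$ is jointly analytic in $(\varphi,x)$. The paths $X(t/q,e^{it}x)$ have period $2\pi q$. This proves Theorem 2.4. ∎

## 4 The KAM scheme and proof of Theorem 2.3

We now solve $E=0$ for $X$ and $\nu$. From here on $0\le\sigma,\rho\le1$. We write $\|\cdot\|_{s,\sigma,\rho}$ for the norm of $\mathcal A^s$ with $w=e^{\sigma|k|}$. For the map $W$ we use the norm $\|\cdot\|'_{\sigma,\rho}$ of $\mathcal A^5$ with $w=(1+|k|)e^{\sigma|k|}$.

### 4.1 Step 1. Hamiltonian form of the linear part

Let $H\subset L^2(D)$ be the space of real functions with zero average on each circle $|x|=r$. On $H$ put $J=\partial_\theta|\partial_\theta|^{-1}$. An operator $B$ is *Hamiltonian* if $JB$ is symmetric, and $U$ is *symplectic* if $U^TJU=J$.

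The torus acts on families of operators $B(\varphi)$ by translating $\varphi$ and conjugating with rotations. This defines $B_k$, $\langle B\rangle$ and $\mathcal DB=\sum i\nu(k)B_k$. A family is *even* if it preserves parity and *odd* if it reverses parity. For operators and for vector-valued functions we set

$$|B|_\sigma=\sum_ke^{\sigma|k|}\|B_k\|_{\mathfrak S_3},\qquad\|y\|_\sigma=\sum_ke^{\sigma|k|}\|y_k\|,$$

where $\mathfrak S_3$ is the Schatten class. Replacing $\mathfrak S_3$ by the operator norm defines $|B|^{op}_\sigma$. These norms satisfy the usual algebra and ideal inequalities.

The operator $\Delta_X-\Delta$ has small coefficients. So Neumann series define two bounded operators $\mathcal A^0\to\mathcal A^2$:

* the Dirichlet inverse $G$ of $-\Delta_X$;
* the operator $\widetilde G$, where $u=\widetilde Gf$ means that $u|_{\partial D}=0$, $\langle u\rangle=0$, and $\Delta_Xu+f$ depends only on $r$.

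In divergence form, the first series also bounds $G\operatorname{div}:\mathcal A^0\to\mathcal A^1$ and $\sum e^{\sigma|k|}\|G_k\|_{H^{-1}\to H^1_0}$.

Suppose $\beta>0$ and put

$$\Lambda=\beta^{1/2}|\partial_\theta|^{1/2},\qquad B=\Lambda G\Lambda J.$$

The family $B$ is Hamiltonian and odd. Since $\beta\partial_\theta=\Lambda J\Lambda$,

$$-\Lambda G\mathcal Lh=(\mathcal D+B)\Lambda h\qquad\text{if }h|_{\partial D}=0.\tag{4.1}$$

The singular values of $|\partial_\theta|^{1/2}:H^1_0\to H$ are $j^{1/2}/z_{j,n}\le z_{j,n}^{-1/2}$. By Weyl's law this operator is in $\mathfrak S_6$. Hence $|B|_\sigma<\infty$.

Fix a small $p$ with $\beta_p>0$. Lemma 3.1, formula (2.3) and the above series show that

$$\zeta\in\mathcal A^4,\quad\beta\in\mathcal A^2,\quad\kappa_i\in\mathcal A^5,\quad G,\quad\widetilde G,\quad\Lambda,\quad B\tag{4.2}$$

are uniformly analytic functions of $(W,\nu,p)$ near the stationary solution. We use $\Lambda$ and $B$ only in norms with $\rho=0$.

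### 4.2 Step 2. Normal form at the stationary solution

For $b=(b_2,\dots,b_K)$ with positive entries and small $\varepsilon>0$, take

$$p_n=\varepsilon\Big(\frac{b_n}{4n^2(n^2-1)}\Big)^{1/2},\qquad\mathfrak b(r)=\sum_nb_nr^{2n-4},\qquad A_b=|\partial_\theta|\,\mathfrak b^{1/2}G_0\mathfrak b^{1/2}.\tag{4.3}$$

A subscript $p$ refers to the stationary solution. By Lemma 3.3, $B_p=\varepsilon^2A_bJ+O(\varepsilon^3)$ in $|\cdot|_1$, together with first derivatives in $b$.

For $j\ge1$, let $\mu_{j,1}(b)>\mu_{j,2}(b)>\cdots$ be the eigenvalues of $A_b$ on functions $f(r)\cos j\theta$. We will excite the modes with eigenvalues $\mu=(\mu_{1,1},\dots,\mu_{1,d})$. Let $\Sigma_b$ be the compact set consisting of $0$ and all the remaining $\pm\mu_{j,n}$.

Lemma A.1 provides $c=c(d)>0$ with the following property. For any $L$ there are $K$ and a closed ball $\mathcal O\subset(0,\infty)^{K-1}$, arbitrarily close in $\ell^1$ to $b^\circ=(1,0,0,\dots)$, on which

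$$\partial_{e(l)}(l\cdot\mu)\ge2c|l|\quad(l\in\mathbb Z^d),\qquad l\cdot\mu\notin\Sigma_b+\Sigma_b\quad(0<|l|\le L).\tag{4.4}$$

Here $e(l)$ is plus or minus a coordinate vector, independent of $b$.

We first remove the dependence of $B_p$ on $\theta$. Consider even Hamiltonian operators $S$ which are independent of $\varphi$, have mean zero, and satisfy $|\mathcal DS|_1<\infty$. The map

$$(S,B)\mapsto(I-\langle\cdot\rangle)\big(e^{-S}\mathcal D(e^S)+e^{-S}Be^S\big)$$

takes values in the odd Hamiltonian operators of mean zero. Its $S$-derivative at $(0,0)$ is the isomorphism $\mathcal D$. The implicit function theorem gives $S_p=O(\varepsilon^2)$ with

$$e^{-S_p}(\partial_\theta+B_p)e^{S_p}=\partial_\theta+A'J,\qquad A'=\varepsilon^2A_b+O(\varepsilon^3)\ \text{ in }C^1(\mathcal O;\mathfrak S_3).$$

The operator $A'$ is symmetric and commutes with rotations and with reflection.

Let $\lambda_i=\varepsilon^2\mu_{1,i}+O(\varepsilon^3)$, $1\le i\le d$, be its first $d$ eigenvalues on functions $f(r)\cos\theta$. Let $\Psi_i(r)\cos\theta$ be normalized eigenfunctions, chosen smoothly in $b$. Let $Q(b)$ be the orthogonal projection onto the span of the functions $\Psi_i\cos\theta$ and $\Psi_i\sin\theta$.

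Let $H_\perp$ be the kernel of $Q$ at the center of $\mathcal O$. Let $I_b:H_\perp\to\ker Q(b)$ be the isometric factor in the polar decomposition of $(I-Q(b))|_{H_\perp}$. It commutes with rotations and with reflection.

On $H'=\mathbb R^d\times\mathbb R^d\times H_\perp$ we use the following structure. Rotations act only on the last factor. Reflection acts on the last factor and changes the sign of the second. Finally $J(\xi,\xi',y)=(\xi',-\xi,Jy)$. Define

$$U_0(\varphi)(\xi,\xi',y)=e^{S_p}\Big(\sum_i\Psi_i(r)\big[\xi_i\cos(\theta-\varphi_i)+\xi_i'\sin(\theta-\varphi_i)\big]+I_by\Big),$$

$$\nu_0=(1+\lambda_1,\dots,1+\lambda_d),\qquad Z_0(\xi,\xi',y)=(0,0,I_b^{-1}A'JI_by).$$

Then $U_0$ is even and symplectic, $|U_0^{\pm1}|_1^{op}\le C$, and $\partial_\varphi U_0$ has finite rank. For $\nu=\nu_0$ we have

$$(\mathcal D+B_p)U_0=U_0(\mathcal D+Z_0).\tag{4.5}$$

Near $b^\circ$ the operators $\partial_{b_n}A_b$ are uniformly bounded, and $\mu_{1,1},\dots,\mu_{1,d+1}$ are uniformly separated. So, once $\varepsilon$ is small in terms of $\mathcal O$, the derivatives $\partial_{b_n}Q$ and $\partial_{b_n}I_b$ are bounded in terms of $d$ alone. Hence

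$$\|\partial_{b_n}Z_0\|\le C_0\varepsilon^2,\qquad C_0=C_0(d).\tag{4.6}$$

We fix $L$ with $cL\ge2C_0+2$, then $K$ and $\mathcal O$, and then any sufficiently small $\varepsilon$. Next we choose a small $\gamma>0$, and last a small amplitude $\delta>0$.

Unless stated otherwise, constants may now depend on everything except $\delta$ and the iteration index. **Norms are taken as the supremum over $b$ plus the Lipschitz seminorm in $b$.** Product estimates, and Taylor estimates for uniformly analytic maps, hold in these norms.

### 4.3 Step 3. Approximate solutions

A *normal form* is an odd Hamiltonian operator in $\mathfrak S_3$, independent of $\varphi$, of the form

$$Z(\xi,\xi',y)=(T\xi',0,Z_\perp y),$$

where $Z_\perp$ commutes with rotations. Then $Z_\perp$ commutes with $J$, so it is skew-adjoint. Let $\Sigma(Z)=\{0\}\cup\operatorname{spec}(iZ_\perp)$. This is a symmetric subset of $\mathbb R$.

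A *state* $(X,\nu,U,Z)$ consists of an admissible map, a frequency, an even symplectic family of isomorphisms $U(\varphi):H'\to H$, and a normal form. Its errors are $E$ and the odd Hamiltonian family $R$ defined by

$$(\mathcal D+B)U=U(\mathcal D+Z+R).\tag{4.7}$$

To construct the first state, put $y_*=U_0(0,(1,\dots,1),0)$. This function is odd, has only modes with $l=\pm\mathbf e_i$, and solves $(\mathcal D+B_p)y_*=0$. On those modes $|\nu_0(k)|\ge\min\lambda_i>0$. So we may define

$$h_*=-\mathcal D^{-1}G_p\Lambda_pJy_* .$$

Then $\Lambda_ph_*=y_*$, and hence $h_*=-\mathcal D^{-1}G_p\beta_p\partial_\theta h_*$. That is, $\mathcal L_ph_*=0$.

The operator $\mathcal D^{-1}G_p\beta_p\partial_\theta$, restricted to these modes, maps $\mathcal A^0$ to $\mathcal A^1$. Lemma B.1 with $f=g=0$ gives $\|h_*\|_{0,1,1}\le C$.

The first state is $(X_p\oplus\delta h_*,\nu_0,U_0,Z_0)$. We denote its map $W$ by $W^0$. By (3.1), (2.4) and (4.5), it satisfies

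$$\|E\|_{0,3/4,1/2}\le C\delta^2,\qquad|R|_{3/4}\le C\delta .$$

Fix $\tau=16(d+2)$ and set

$$\eta_n=\delta^{\frac34(\frac32)^n},\qquad N_n=4^n\lceil\log^2\delta\rceil,\qquad\sigma_n=\tfrac12+2^{-n-2},\qquad\rho_n=N_n^{-2\tau-3}.$$

**Proposition 4.1.** *Let $\delta$ be small. Suppose that a state, defined for $b$ in a compact subset of $\mathcal O$, satisfies*

$$\delta^{-1}\|W-W^0\|'_{\sigma_n,\rho_n}+|\nu-\nu_0|+|U_0^{-1}U-I|_{\sigma_n}+|Z-Z_0|_0\le\delta^{1/2},\tag{4.8}$$

$$\delta^{-1}\|E\|_{0,\sigma_n,\rho_n}+|R|_{\sigma_n}\le\eta_n,\tag{4.9}$$

$$|\nu(k)+s+s'|\ge\gamma|k|^{-\tau}\qquad\text{for }0<|k|\le N_n,\quad s,s'\in\Sigma(Z).\tag{4.10}$$

*Then there is a new state on the same set which satisfies (4.9) with index $n+1$. The increments of $\delta^{-1}W$, $\nu$, $U_0^{-1}U$ and $Z$ are at most $CN_n^C\eta_n$, in the norms of (4.8) with index $n+1$.*

We prove this in Steps 4 and 5, dropping the index $n$. Let $\Pi$ be the projection onto $0<|k|\le N$. We write $O_*(a)$ for a term of norm at most $CN^Ca$.

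In these estimates we may decrease $\sigma$ by $(\sigma_n-\sigma_{n+1})/10$ and halve $\rho$, up to ten times. Derivatives in $\varphi$ and $\theta$ therefore cost a factor $O_*(1)$. So do derivatives in $x$, in norms with $\rho>0$. The part $|k|>N$ of any term, which we call its *tail*, gains a factor

$$e^{-N(\sigma_n-\sigma_{n+1})/10}\le\eta .$$

By (4.10) and Lemma B.2, the operators $\mathcal D$, $\mathcal D+Z$ and $\mathcal D+[Z,\cdot]$ are invertible on each component with $0<|k|\le N$. For each $b$, their inverses are bounded by $C|k|^{3\tau}$. By the resolvent identity, the inverses are $O_*(1)$ in Lipschitz norm.

Put $\hat\kappa_i=-\kappa_i/\delta$ and $\mathbf t_i=U^{-1}\Lambda\hat\kappa_i$. Both are even. From (4.8) and (4.2) we get $\hat\kappa_i=-\partial_{\varphi_i}h_*+O(\delta^{1/2})$, and so

$$\mathbf t_i=(\mathbf e_i,0,0)+O(\delta^{1/2}).\tag{4.11}$$

The mean of any even $H'$-valued function lies in $\mathbb R^d\times0\times0$, because $H_\perp$ contains no nonzero rotation-invariant vector. By (4.11), the vectors $\langle\mathbf t_i\rangle$ form a basis of this space, close to the standard one.

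### 4.4 Step 4. The linearized equation

**Lemma 4.2.** *There are $a\in\mathbb R^d$ and an odd function $h=\Pi h$ vanishing on $\partial D$, both $O_*(\delta\eta)$, such that*

$$(I-\langle\cdot\rangle)\big(E+\mathcal Lh-a\cdot\Delta_X\hat\kappa\big)=O_*(\delta\eta^2).\tag{4.12}$$

*These bounds hold with the given $\rho>0$.*

*Proof.* In parts 1 and 2 we use norms with $\rho=0$.

*1. Choice of the vorticity profile.* For even $g\in\mathcal A^0$, define $a\in\mathbb R^d$ by $\langle U^{-1}\Lambda Gg+a\cdot\mathbf t\rangle=0$. Then set

$$z=(\mathcal D+Z)^{-1}\Pi(U^{-1}\Lambda Gg+a\cdot\mathbf t),\qquad y=Uz,\qquad u=G(g-\Lambda Jy)+a\cdot\hat\kappa.\tag{4.13}$$

These are linear functions of $g$, of size $O_*(\|g\|)$, with $u\in\mathcal A^2$.

Consider the map $\mathcal Tf=\langle u(f)\rangle$, from radial $L^2$ functions to radial $H^2\cap H_0^1$ functions. We claim that for each $b$

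$$\|\mathcal T-G_0\|\le C'\varepsilon+o(1).\tag{4.14}$$

Here $C'$ is independent of $\varepsilon$ and $\gamma$, and $o(1)\to0$ as $\delta\to0$, uniformly in $n$ and $b$.

Let $\|f\|_{L^2}=1$. Since $\partial_\theta^{-1}$ is bounded on $H$, a Neumann series gives

$$y_0=(\partial_\theta+B_p)^{-1}\Lambda_pG_pf,\qquad\|y_0\|_1\le C'\varepsilon .$$

By (4.5), the function $z_0=U_0^{-1}y_0$ solves $(\mathcal D+Z_0)z_0=U_0^{-1}\Lambda_pG_pf$, with frequency $\nu_0$.

The formula for $U_0$ shows that $U_0^{-1}$ sends functions independent of $\varphi$ to functions of mean zero. Together with (4.8), this gives

$$a(f)=o(1),\qquad\|(\mathcal D+Z)(z(f)-\Pi z_0)\|_{1/2}=o(1).$$

The bound $C|k|^{3\tau}$ on the inverse does not depend on $n$, and $N\ge N_0\to\infty$. Thus $\|z(f)-z_0\|_{1/4}=o(1)$. Consequently $u(f)=G_p(f-\Lambda_pJy_0)+o(1)$, which proves (4.14).

Since $\varepsilon$ is small, $\mathcal T$ has a uniformly bounded inverse. The Lipschitz norm of this inverse is $O_*(1)$. From now on we use (4.13) with

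$$g=E-\mathcal T^{-1}\langle u(E)\rangle .$$

Then $\langle u\rangle=0$, and $a,z,y,u$ are all $O_*(\delta\eta)$. Since $g-E$ depends only on $r$,

$$u=\widetilde G(E-a\cdot\Delta_X\hat\kappa-\Lambda Jy).\tag{4.15}$$

*2. An approximate solution with $\rho=0$.* Put $\tilde h=\mathcal D^{-1}\Pi u$, which is odd. Using (4.13), the tail estimate and (4.7), we find

$$\Lambda u=U(\mathcal D+Z)z-By+O_*(\delta\eta^2)=\mathcal Dy-URz+O_*(\delta\eta^2).$$

Now $URz=O_*(\delta\eta^2)$ and $\langle y\rangle=0$. Hence $\Lambda\tilde h-y=O_*(\delta\eta^2)$. Define

$$\mathcal K=-\mathcal D^{-1}\Pi\widetilde G\beta\partial_\theta\Pi,\qquad g_1=\mathcal D^{-1}\Pi\widetilde G(E-a\cdot\Delta_X\hat\kappa).$$

By (4.15),

$$\tilde h-\mathcal K\tilde h-g_1=\mathcal D^{-1}\Pi\widetilde G\Lambda J(\Lambda\tilde h-y)=O_*(\delta\eta^2).$$

*3. Regularity across the level curves.* The bound $g_1=O_*(\delta\eta)$ holds with the given $\rho>0$. Both for this $\rho$ and for $\rho=0$, the norm of $\mathcal K:\mathcal A^0\to\mathcal A^2$ is at most $CN^{2\tau+2}$.

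Apply Lemma B.1 with $M=N^{2\tau+3}$, so that $\rho M\le1$. We obtain an odd $h_1=O_*(\delta\eta)$ with

$$h_1-\mathcal Kh_1-g_1=O_*(\delta\eta^2),$$

now in norms with $\rho>0$.

Set $h=\mathcal Kh_1+g_1$. This function is odd, vanishes on $\partial D$, and equals $\Pi h$. Also $h-\mathcal Kh-g_1=\mathcal K(h_1-h)=O_*(\delta\eta^2)$ in $\mathcal A^2$. Applying $\mathcal D$ and estimating a tail gives

$$\mathcal Dh=\widetilde G(E-a\cdot\Delta_X\hat\kappa-\beta\partial_\theta h)+O_*(\delta\eta^2).$$

Applying $(I-\langle\cdot\rangle)\Delta_X$ yields (4.12). ∎

### 4.5 Step 5. The new state

Put $X_+=X\oplus h$, $\alpha=a/\delta$ and $\nu_+=\nu+\alpha$. Then $\alpha=O_*(\eta)$ and $\alpha\cdot\kappa=-a\cdot\hat\kappa$.

The function $\zeta$ is affine in $\nu$. So by (3.1), the remainder after its linearization is $O_*(\|h\|^2+|\alpha|\|h\|)$. Also $\{h,E\}=O_*(\delta^2\eta^2)$. Therefore (2.4) and (4.12) give

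$$E_+=O_*(\delta\eta^2).\tag{4.16}$$

If we keep $U$ and $Z$ unchanged, the remainder in (4.7) becomes

$$\widetilde R=R+U^{-1}\big(\alpha\cdot\partial_\varphi U+(B_+-B)U\big)=O_*(\eta).$$

Let $S=\Pi S$ solve $\mathcal DS+[Z,S]=-\Pi\widetilde R$. Then $S=O_*(\eta)$. By uniqueness, $S$ is real, even and Hamiltonian. Put $U_+=Ue^S$. Expanding the exponentials and estimating the tail of $\widetilde R$, we get

$$U_+^{-1}(\mathcal D_++B_+)U_+=\mathcal D_++Z+\langle\widetilde R\rangle+O_*(\eta^2).\tag{4.17}$$

The operator $Z+\langle\widetilde R\rangle$ commutes with rotations, so it preserves $\mathbb R^{2d}$ and $H_\perp$. Since it is odd and Hamiltonian, it has the form

$$(\xi,\xi',y)\mapsto Z_+(\xi,\xi',y)+(0,T'\xi,0),$$

where $Z_+$ is a normal form and $Z_+-Z=O_*(\eta)$.

It remains to show that $T'$ is quadratically small. Applying (2.5) and (4.1) to $(X_+,\nu_+)$ gives

$$(\mathcal D_++B_+)U_+\mathbf t_i^+=\delta^{-1}\Lambda_+G_+\big(\partial_{\varphi_i}E_+-\{\kappa_i^+,E_+\}\big)=O_*(\eta^2).$$

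Insert (4.17) and take the mean. We have $\langle\mathbf t^+_i\rangle=(\xi^i,0,0)$ with $\xi^i=\mathbf e_i+O(\delta^{1/2})$, and $Z_+$ annihilates these vectors. Thus $T'\xi^i=O_*(\eta^2)$ for every $i$. It follows that $T'=O_*(\eta^2)$, and so $R_+=O_*(\eta^2)$.

For small $\delta$ we have $CN_n^C\eta_n^2\le\eta_{n+1}$ for all $n$. With (4.16), this proves Proposition 4.1. ∎

### 4.6 Step 6. Convergence and the measure estimate

Let $\mathcal O_0=\mathcal O$ and $N_{-1}=0$. Given the $n$-th state on $\mathcal O_n$, let $\mathcal O_{n+1}\subset\mathcal O_n$ be the compact set where

$$|\nu_n(k)+s+s'|\ge2\gamma|k|^{-\tau}\qquad\text{for }N_{n-1}<|k|\le N_n,\quad s,s'\in\Sigma(Z_n).\tag{4.18}$$

For small $\delta$ and all $m$,

$$\sum_{n\ge0}CN_n^C\eta_n\le\delta^{1/2},\qquad(N_m+2)\sum_{n\ge m}CN_n^C\eta_n\le\gamma N_m^{-\tau}.$$

The first inequality propagates (4.8). The second shows that the conditions (4.18) imposed up to step $n$ imply (4.10) on $\mathcal O_{n+1}$. So the iteration continues indefinitely on $\mathcal O_\infty=\bigcap_n\mathcal O_n$.

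**Lemma 4.3.** *We have $|\mathcal O\setminus\mathcal O_\infty|\le C\gamma^{1/16}$, with $C$ independent of $\gamma$ and $\delta$.*

*Proof.* Each $k=(l,j)$ appears in (4.18) for exactly one $n$.

If $l=0$, the condition holds because $|j|\ge1$ and $\Sigma(Z_n)$ is small.

Suppose $0<|l|\le L$. Up to an integer, $\nu_n(k)+s+s'$ lies within $O(\varepsilon^3+\delta^{1/2})$ of $\varepsilon^2(l\cdot\mu+\Sigma_b+\Sigma_b)$. By (4.4) and compactness, the condition holds when $\gamma$ is small.

Suppose $|l|>L$. List the nonnegative eigenvalues of $i(Z_n)_\perp$ as $s_1\ge s_2\ge\cdots$, adding zeros if necessary. Put $s_0=0$ and $s_{-m}=-s_m$. The $\mathfrak S_3$ bound gives $|s_m|\le C|m|^{-1/3}$ for $m\neq0$.

By the min-max principle, (4.6) and (4.8), each $s_m$ has Lipschitz constant at most $C_0\varepsilon^2+\delta^{1/2}$ in the direction $e(l)$. By (4.4) and (4.8), $\nu_n(k)$ increases in that direction at rate at least $c|l|\varepsilon^2$. By the choice of $L$, every function $\nu_n(k)+s_m+s_{m'}$ then increases at rate at least $\varepsilon^2$ on $\mathcal O_n$. Fubini's theorem gives

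$$\big|\{b\in\mathcal O_n:|\nu_n(k)+s_m+s_{m'}|\le t\}\big|\le Ct.\tag{4.19}$$

Define $\vartheta$ by $\vartheta^{16}=2\gamma|k|^{-\tau}$. Suppose that (4.18) fails for $s_m,s_{m'}$, with $|s_m|\ge|s_{m'}|$. There are three cases.

* If $|s_m|\le\vartheta$, then $|\nu_n(k)|\le3\vartheta$.
* If $|s_m|>\vartheta$ and $|s_{m'}|\le\vartheta^4$, then $|m|\le C\vartheta^{-3}$ and $|\nu_n(k)+s_m|\le2\vartheta^4$.
* Otherwise $|m|\le C\vartheta^{-3}$, $|m'|\le C\vartheta^{-12}$ and $|\nu_n(k)+s_m+s_{m'}|\le\vartheta^{16}$.

By (4.19), each case removes a set of measure at most $C\vartheta\le C\gamma^{1/16}|k|^{-d-2}$. Summing over $k\in\mathbb Z^{d+1}\setminus\{0\}$ proves the lemma. ∎

*Proof of Theorem 2.3.* Let $b\in\mathcal O_\infty$. By Lemma 3.1(c), the $n$-th increment of $W$ is at most $C_mN_n^{C_m}\delta\eta_n$ in $C^m(\mathbb T^d\times\overline D)$. So the maps converge in $C^\infty$ to an admissible $X$, and the frequencies converge to some $\nu$. The limit satisfies $E=0$ and

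$$X=X_p+\delta\{h_*,X_p\}+o(\delta),\qquad F=F_p+o(\delta)\qquad\text{in every }C^m.$$

Lemma 2.1 gives a solution of (1.1). Property 2 holds because $\beta_p>0$. Taking $s=s'=0$ in (4.10) and passing to the limit shows that $(\nu,1)$ is Diophantine.

The vorticity is

$$F\circ X^{-1}=\Big(F_p+\delta\,\Lambda_pJe^{S_p}\sum_{i=1}^d\Psi_i(r)\sin(\theta-\varphi_i)\Big)\circ X_p^{-1}+o(\delta)\qquad\text{in }C^1 .$$

The operator $\Lambda_pJe^{S_p}$ is injective on $H$. Hence the coefficient of $\delta$ is an embedding of $\mathbb T^d$. Embeddings of a compact manifold are stable under $C^1$-small perturbations, so property 1 follows.

Now take $\gamma=2^{-m}$ for large $m$. Choose $\delta=\delta_m$ so small that the construction applies and $V$ is within $1/m$ of the stationary velocity in $C^m$. By Lemma 4.3 and the Borel–Cantelli lemma, almost every $b\in\mathcal O$ belongs to all but finitely many of the resulting sets $\mathcal O_\infty$. This gives the sequence and property 3.

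Finally, let $\mathcal P$ be the union, over all sufficiently small $\varepsilon$, of the images of the interior of $\mathcal O$ under (4.3). This set is open and has $0$ in its closure. It is covered by countably many of these images, so the conclusion holds for almost every $p\in\mathcal P$. ∎

## Appendix A. The linear frequencies

**Lemma A.1.** *There is $c=c(d)>0$ with the following property. For every $L$ and every $\ell^1$ neighborhood of $b^\circ$, that neighborhood contains a closed ball $\mathcal O\subset(0,\infty)^{K-1}$, for some $K$, on which (4.4) holds.*

*Proof.* Formula (4.3) defines $A_b$ on a neighborhood of the closed convex set

$$\mathcal C=\{b\in\ell^1:\ b_2\ge1,\ b_n\ge0\}.$$

For fixed $j$, the eigenvalue problem is a Sturm–Liouville problem with a Dirichlet condition at $r=1$. So the $\mu_{j,n}$ are simple, and hence analytic in $b$. At $b^\circ$,

$$\partial_{b_m}\mu_{j,n}=c_{j,n}\int_0^1r^{2m-4}J_j(z_{j,n}r)^2\,r\,dr,\qquad c_{j,n}>0.$$

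We claim that the differentials of the $\mu_{j,n}$ at $b^\circ$ are linearly independent. By Weierstrass' theorem, a finite linear relation among them gives one among the entire functions $J_j(z_{j,n}r)^2$. By Siegel's theorem, Bessel functions of distinct positive integer orders have no common positive zeros [22, §15.28]. So the $z_{j,n}$ are pairwise distinct. Since

$$|J_j(izy)|^2\sim\frac{e^{2zy}}{2\pi zy}\qquad\text{as }y\to+\infty,$$

the relation is trivial. This proves the claim.

In particular, some $d\times d$ minor of $\partial_b\mu$ is nonzero at $b^\circ$. This gives the first condition in (4.4) on a neighborhood of $b^\circ$, with $c$ depending only on $d$.

Next, no nontrivial finite integer combination of the $\mu_{j,n}$ vanishes on a nonempty relatively open subset of $\mathcal C$. Otherwise it would vanish on all of $\mathcal C$, by analyticity along segments, and its differential at $b^\circ$ would be zero.

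By Baire's theorem, there are points $b\in\mathcal C$ arbitrarily near $b^\circ$ at which none of these countably many combinations vanishes. At such a point the second condition in (4.4) holds.

That condition is open. Indeed, it involves finitely many $l$, and the compact set $\Sigma_b$ depends continuously on $b$ by the min-max principle. So we may replace $b$ by a nearby point of $(0,\infty)^{K-1}$, with $K$ large enough to include the indices of the minor. We take $\mathcal O$ to be a small ball around that point. ∎

## Appendix B. Two linear estimates

In the first lemma $\sigma$ is fixed, and $\|\cdot\|_{(\rho)}=\|\cdot\|_{0,\sigma,\rho}$.

**Lemma B.1.** *Let $M\ge1$ be an integer. Let $\mathcal K:\mathcal A^0\to\mathcal A^1$ preserve parity and have norm at most $M/2$, both for a given $\rho$ and for $\rho=0$. Let $\tilde h$ and $g$ be odd, with $\|\tilde h\|_{(0)}$ and $\|g\|_{(\rho)}$ finite, and put $f=\tilde h-\mathcal K\tilde h-g$. Then there is an odd $h_1$ with*

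$$\|h_1\|_{(\rho)}\le2e^{\rho M}\|\tilde h\|_{(0)}+2\|g\|_{(\rho)},\qquad\|h_1-\tilde h\|_{(0)}\le2\|f\|_{(0)},$$

$$\|h_1-\mathcal Kh_1-g\|_{(\rho)}\le(1+M)e^{\rho M}\|f\|_{(0)}.$$

*Proof.* Let $P$ be the $L^2(D)$-orthogonal projection onto polynomials of degree at most $M$. It commutes with rotations and with reflection, and $\|Pu\|_{(\rho)}\le e^{\rho M}\|u\|_{(0)}$.

The orthogonal polynomials of degree $n$ on $D$ are eigenfunctions of $-\operatorname{div}((I-x\otimes x)\nabla)$, with eigenvalue $n(n+2)$. Hence $\|(I-P)u\|_{L^2}\le M^{-1}\|\nabla u\|_{L^2}$. Also, $I-P$ does not raise degrees. So $(I-P)\mathcal K$ has norm at most $1/2$ in both spaces.

Let $h_1$ be the solution of

$$h_1=P\tilde h+(I-P)(\mathcal Kh_1+g).$$

This gives the first bound. The other two follow from the identities

$$h_1-\tilde h=(I-P)\big(\mathcal K(h_1-\tilde h)-f\big),\qquad h_1-\mathcal Kh_1-g=P\big(f-\mathcal K(h_1-\tilde h)\big).\qquad∎$$

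The next argument is due to Bhatia, Davis and McIntosh [7] in the skew-adjoint case.

**Lemma B.2.** *Let $Z$ be a normal form with $\|Z\|\le1$. Let $a\in\mathbb R$ and $0<\vartheta\le1$ satisfy $|a+s+s'|\ge\vartheta$ for all $s,s'\in\Sigma(Z)$. Then $ia+Z$ on the complexification of $H'$, and $ia+[Z,\cdot]$ on $\mathfrak S_3$, have inverses of norm at most $C\vartheta^{-3}$.*

*Proof.* Write $Z=Z'+Z''$, where $Z'=0\oplus Z_\perp$ is compact and skew-adjoint. Then $Z''$ commutes with $Z'$, and $(Z'')^2=0$.

Take a smooth function equal to $1/x$ for $|x|\ge1$. It belongs to $H^1(\mathbb R)$, so it equals $\int m(t)e^{itx}dt$ for some $m\in L^1$. Testing on eigenvectors of $Z'$ shows that

$$(ia+[Z',\cdot])^{-1}R=\frac1{i\vartheta}\int m(t)\,e^{ita/\vartheta}e^{tZ'/\vartheta}Re^{-tZ'/\vartheta}\,dt .$$

This operator has norm at most $\|m\|_{L^1}/\vartheta$ on $\mathfrak S_3$. The operator $[Z'',\cdot]$ commutes with it and has cube zero. A Neumann series with three terms gives the bound for $ia+[Z,\cdot]$.

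For $ia+Z$, use the spectral theorem for $Z'$ and a series with two terms. ∎
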